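\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{letterprop}[letterthm]{Proposition}

\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cK}{\mathcal{K}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}
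\newcommand{\cR}{\mathcal{R}}\newcommand{\cU}{\mathcal{U}}\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\core}{\operatorname{c}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\id}{\operatorname{id}}
\newcommand{\class}{\operatorname{class}}
\newcommand{\ot}{\otimes}\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\vphi}{\varphi}\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Type III$_1$ factors without discrete decompositions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We construct a continuum of type III$_1$ factors with separable predual that cannot be written, in a nontrivial way, as the crossed product of any von Neumann algebra by any infinite discrete group. Connes obtained such examples for crossed products of semifinite algebras by abelian groups. Our factors have no irreducible regular subfactor with expectation of infinite index. The proof shows that every discrete decomposition must respect a canonical state.
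\end{abstract}

\section{Introduction}

The structure theory of type III factors rests on crossed products. A factor of type III$_\lambda$ with $0 \leq \lambda < 1$ is the crossed product of a semifinite von Neumann algebra by $\Z$ \cite{Con73}, and a factor of type III$_1$ is the crossed product of a II$_\infty$ factor by $\R$ \cite{Tak73}. Whether III$_1$ factors also have a \emph{discrete} decomposition was first addressed in \cite{Con74}. There, Connes constructed III$_1$ factors that are not the crossed product of a semifinite algebra by a discrete abelian group. Later, nonamenable free Araki-Woods factors were shown to have no Cartan subalgebra, and hence no group measure space decomposition \cite{HR11}.

These results restrict the algebra on which the group acts. They leave open the general form of the problem: \emph{is every type III factor, in a nontrivial way, the crossed product of some von Neumann algebra by some infinite discrete group?} In type II$_1$, factors without nontrivial crossed product decompositions were found only recently \cite{FIT26}. In type III$_1$, the outer automorphism group can be as small as $\R$ \cite{Cha25}, and can be prescribed in great generality \cite{NV26}. Through dual actions, this obstructs decompositions by abelian groups. It does not do so for arbitrary groups, and the factors of \cite{NV26} are themselves crossed products by infinite groups. In this paper, we give a negative answer to the general problem.

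We allow $2$-cocycles. So, a \emph{decomposition} of a factor $M$ over a countable group $\Gamma$ consists of a von Neumann subalgebra $N \subset M$, a faithful normal conditional expectation $E_N : M \to N$ and unitaries $(w_g)_{g \in \Gamma}$ that, together with $N$, generate $M$ and satisfy
\begin{equation}\label{eq.decomp}
w_e = 1 \; , \quad w_g N w_g^* = N \; , \quad w_g w_h \in N w_{gh} \; , \quad E_N(w_g) = 0 \;\;\text{if $g \neq e$.}
\end{equation}
Every type III factor can be written as $M \cong (M \ovt \ell^\infty(\Gamma)) \rtimes \Gamma$, whatever the group $\Gamma$. To discard these trivial examples, we say that a decomposition is \emph{induced from a finite subgroup} if $\cZ(N)$ is atomic and $\Gamma$ permutes its minimal projections transitively, with finite stabilizers. A corner of $M$ is then a cocycle crossed product of a direct summand of $N$ by a finite group.

Our factors are amalgamated free products of a II$_1$ factor $Q$ and an amenable algebra $P$. Put $G = \mathrm{PSL}_2(\Q)$ and let $U < B < G$ be the subgroups of unipotent, resp.\ arbitrary, upper triangular matrices. By \cite{Pop21}, we can fix a hyperfinite II$_1$ subfactor $S \subset L(G)$ such that the $S$-$S$-bimodule $\ell^2(G) \ominus L^2(S)$ and the $S$-$L(B)$-bimodule $\ell^2(G)$ are multiples of the coarse bimodules. With $\Z/2\Z$ acting by the flip, we define
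$$\Lambda = (G \times G) \rtimes \Z/2\Z \; , \quad Q = L(\Lambda) \; , \quad R = L(B) \ovt S \subset Q \; .$$

Next, let $\K \subset \R$ be a countable subfield. Denote by $H_0$ the group of transformations of $\R^2$ generated by the translations $t_b$, $b \in \K^2$, and by $k = \operatorname{diag}(2,1/2)$. Let $V$ be the additive group of affine functions $\R^2 \to \R$ with coefficients in $\K$. Put $H = V \rtimes H_0$, where $h f h^{-1} = f \circ h^{-1}$. Let $S_\infty$ be the injective II$_\infty$ factor, with a flow $(\theta_r)_{r \in \R}$ satisfying $\Tr \circ \theta_r = e^{-r} \Tr$. The solvable group $H$ acts on $D = L^\infty(\R^2) \ovt S_\infty$ by
$$(\alpha_h x)(s) = x(h^{-1} s) \;\;\text{for $h \in H_0$,} \qquad (\alpha_f x)(s) = \theta_{f(s)}(x(s)) \;\;\text{for $f \in V$.}$$
For every von Neumann algebra $X$, we write $\wt X = X \ovt B(\ell^2(\N)) \ovt B(\ell^2(\N))$. The action of $H_0$ on $\R^2$ is essentially free, ergodic and measure preserving. By \cite{CFW81}, we can therefore identify
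\begin{equation}\label{eq.ident}
D \rtimes H_0 = \wt R \; , \quad\text{with}\quad L^\infty(\R^2) = L(U) \ovt \ell^\infty(\N) \quad\text{and}\quad S_\infty = S \ovt B(\ell^2(\N)) \; .
\end{equation}
Then $D \rtimes H = \wt P$ for an amenable von Neumann algebra $P \supset R$, which comes with a canonical conditional expectation onto $R$. We define
\begin{equation}\label{eq.M}
M_\K = Q \ast_R P \; , \quad\text{with the faithful normal state}\;\; \vphi = \tau \circ E_R \; .
\end{equation}

\begin{letterthm}\label{thm.main}
The von Neumann algebra $M_\K$ is a factor of type III$_1$ with separable predual. Every decomposition of $M_\K$ over a countable group is induced from a finite subgroup.
\end{letterthm}

By \cite{Con73}, no factor of type III$_\lambda$ with $\lambda < 1$ has this property. Note that Theorem \ref{thm.main} does not rule out crossed products by finite groups.

\begin{lettercor}\label{cor.main}
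Let $M = M_\K$.
\begin{enumerate}
\item $M$ is not the crossed product of a factor by an infinite discrete group.
\item $M$ is not the crossed product of a semifinite von Neumann algebra by any discrete group.
\item Every irreducible regular subfactor of $M$ with expectation has finite index.
\end{enumerate}
\end{lettercor}

Theorem \ref{thm.main} covers many different factors.

\begin{letterprop}\label{prop.many}
The family $(M_\K)_\K$ contains a continuum of pairwise nonisomorphic factors.
\end{letterprop}

As in \cite{PV10}, we study an unknown decomposition through its dual coaction $\Delta$. We locate $\Delta(Q)$ with the deformation of \cite{IPP08} and Popa's spectral gap argument \cite{Pop08}, following \cite{CH10,BHR14}. Coarse hyperfinite subfactors also play a role in \cite{FIT26}. The idea that a nonamenable centralizer singles out a state, and that this can be detected in the continuous core, is due to \cite{HSV19}.

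Three further steps are needed. First, we deduce from the coassociativity of $\Delta$ that $\Delta$ is inner on the unitaries implementing the modular group of $\vphi$ (Theorem \ref{thm.modular}). So, the Fourier coefficients of these unitaries are uniformly concentrated on finite subsets of $\Gamma$. Second, this concentration passes to the Radon-Nikodym derivatives of the action $\alpha$, which generate $L^\infty(\R^2)$. It then passes to $U$ and, by bounded generation in the spirit of \cite{Sha99}, to all of $\Lambda$. Third, the Heisenberg relations in $H$ and the discreteness of $\Gamma$ allow us to go from $Q$ to $M$.

\section{Preliminaries}

All von Neumann algebras have separable predual. Given a faithful normal state $\vphi$ on $M$, we realize the continuous core as $\core(M) = M \rtimes_{\sigma^\vphi} \R$, with canonical unitaries $(\lambda_t)_{t \in \R}$ generating $L_\vphi(\R)$. The canonical trace $\Tr$ is semifinite on $L_\vphi(\R)$. The dual action $\widehat\sigma$ scales $\Tr$, satisfies $\widehat\sigma_s(\lambda_t) = e^{-ist}\lambda_t$ and has $M$ as its fixed point algebra. The core, its trace and the dual action do not depend on $\vphi$. A projection in a semifinite algebra will be called finite if it has finite trace.

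We use Popa's intertwining relation in its semifinite form \cite{CH10}. Let $p \in \cM$ be a finite projection, let $A \subset p\cM p$ and let $\cM_1 \subset \cM$ be a subalgebra on which $\Tr$ is semifinite. Then $A \prec \cM_1$ means that there exist a normal $*$-homomorphism $\eta : A \to M_n(\cM_1)$, with $\eta(p)$ finite, and a nonzero partial isometry $v \in M_{1,n}(p\cM)$ such that $av = v\eta(a)$ for all $a \in A$.

Let $\cM = \cM_1 \ast_{\cM_0} \cM_2$ be a semifinite amalgamated free product with respect to trace preserving expectations. Put $\widehat\cM = \cM \ast_{\cM_0} (\cM_0 \ovt L(\mathbb{F}_2))$. The deformation of \cite{IPP08} is a continuous trace preserving flow $(\vartheta_t)$ on $\widehat\cM$. It satisfies Popa's transversality inequality
\begin{equation}\label{eq.transv}
\|\vartheta_{2t}(x) - x\|_2 \leq 2 \, \|\vartheta_t(x) - E_\cM(\vartheta_t(x))\|_2 \quad\text{for all $x \in \cM \cap L^2(\cM)$.}
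\end{equation}

\begin{theorem}[{\cite[Section 3]{BHR14}}]\label{thm.BHR}
Let $p \in \cM$ be a finite projection and $A \subset p\cM p$ a von Neumann subalgebra. Assume that $\|\vartheta_t(a) - a\|_2 \to 0$ as $t \to 0$, uniformly on the unit ball of $A$. Then for every nonzero projection $q \in A' \cap p\cM p$, we have $Aq \prec \cM_1$ or $Aq \prec \cM_2$.
\end{theorem}

Denote by $\class(\vphi)$ the spectral measure class of the logarithm of the modular operator of $\vphi$. The following result is only needed for Proposition \ref{prop.many}. It relies on \cite[Corollary 3.2]{HSV19}.

\begin{proposition}[{\cite[Proposition 3.2]{VV22}}]\label{prop.VV}
Let $\psi$ and $\vphi$ be faithful normal states on $M$. If $M^\psi$ is a factor and $L_\psi(\R)p \prec L_\vphi(\R)$ inside $\core(M)$, for some nonzero finite projection $p \in L_\psi(\R)$, then $\class(\psi)$ is absolutely continuous with respect to $\class(\vphi)$.
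\end{proposition}

We now introduce the notation attached to a decomposition \eqref{eq.decomp}. The expectation $E_N$ gives a trace preserving inclusion $\core(N) \subset \core(M)$. Together with the unitaries $w_g$, it satisfies the relations \eqref{eq.decomp} for the trace preserving expectation. For a finite set $F \subset \Gamma$, we write $\Pi_F$ for the orthogonal projection of $L^2(\core(M))$ onto $\bigoplus_{g \in F} w_g L^2(\core(N))$.

Let $(\cN,\tau)$ be a tracial von Neumann algebra and $\pi : \Gamma \to \cU(\cN)$ a homomorphism. Conjugation by the unitary $W = \sum_g \Pi_{\{g\}} \ot \pi(g)$ defines a trace preserving embedding
\begin{equation}\label{eq.Deltapi}
\Delta_\pi : \core(M) \to \core(M) \ovt \cN : \Delta_\pi(a w_g) = W(aw_g \ot 1)W^* = a w_g \ot \pi(g) \; ,
\end{equation}
where $a \in \core(N)$ and $g \in \Gamma$. It intertwines $\widehat\sigma$ and $\widehat\sigma \ot \id$. The dual coaction $\Delta$ is obtained by taking for $\pi(g)$ the canonical unitaries $\ell_g \in L(\Gamma)$.

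Denote by $M_1 = (JNJ)' \cong B(\ell^2(\Gamma)) \ovt N$ the basic construction. We view $M_1$ as a subalgebra of $B(\ell^2(\Gamma)) \ovt \core(N)$, the basic construction for $\core(N) \subset \core(M)$. In this way, $M_1$ also acts normally on $L^2(\core(M))$ and contains the projections $\Pi_F$. The automorphisms $\beta_g = \Ad(Jw_gJ)$ define an action of $\Gamma$ on $M_1$ with fixed point algebra $M$. So, $T = \sum_g \beta_g$ is a faithful normal operator valued weight from $M_1$ to $M$. It satisfies $T(\Pi_F) = |F| \, 1$.

We finally record the structure of ergodic integrable actions of countable groups.

\begin{lemma}\label{lem.integrable}
Let $\beta$ be an action of a countable group $\Gamma$ on a von Neumann algebra $\cB$ with $\cB^\beta = \C 1$. Assume that $\sum_g \beta_g(a)$ is bounded for some nonzero positive $a \in \cB$.
\begin{enumerate}
\item $\cZ(\cB)$ is atomic and $\Gamma$ permutes its minimal projections transitively, with finite stabilizers.
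\item Given minimal projections $z,z' \in \cZ(\cB)$, only finitely many automorphisms of $\cB$ commute with $\beta$ and map $z$ to $z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ We may assume that $\sum_g \beta_g(a) = 1$. Let $(U_g)$ be the canonical implementation of $\beta$ on $L^2(\cB)$. By ergodicity, $\cB$ and the unitaries $U_g$ generate $B(L^2(\cB))$. The isometry
$$L^2(\cB) \to L^2(\cB) \ot \ell^2(\Gamma) : \xi \mapsto \sum_g J\beta_g(a)^{1/2}J\xi \ot \delta_g$$
intertwines $b \in \cB$ with $b \ot 1$, and $U_g$ with $U_g \ot \ell_g$. We thus get a central projection $c \in \cB \rtimes \Gamma$ and an isomorphism $(\cB \rtimes \Gamma)c \cong B(L^2(\cB))$ sending $bc$ to $b$. By ergodicity, $E_\cB(c)$ is a positive scalar. So, a multiple of $E_\cB$ defines a normal conditional expectation of $B(L^2(\cB))$ onto $\cB$. Hence, $\cB$ is a direct sum of type I factors \cite{Tom59}, and $\Gamma$ permutes the summands transitively.

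Take a summand $\cB z = B(K)$ with $az \neq 0$. Its stabilizer $\Sigma$ acts ergodically on $B(K)$, and thus through an irreducible projective representation $\pi$. Since $az$ dominates a nonzero positive operator of rank one, we find a unit vector $\xi \in K$ and $C > 0$ such that
$$\sum_{g \in \Sigma} |\langle \xi',\pi(g)\xi \rangle|^2 \leq C\|\xi'\|^2 \quad\text{for all $\xi' \in K$.}$$
So, $\pi$ is contained in a twisted regular representation. It thus generates a finite von Neumann algebra, so that $\dim K < \infty$. Summing over an orthonormal basis gives $|\Sigma| \leq C \dim K$.

2.\ It suffices to consider $z' = z$. An automorphism that fixes $z$ and commutes with $\beta$ is determined by its restriction $\Ad u$ to $B(K)$. There is a character $\chi$ of $\Sigma$ with $\beta_g(u) = \chi(g)u$ for all $g \in \Sigma$. By ergodicity, $\chi$ determines $u$ up to a scalar.
\end{proof}

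\section{Relative commutants and the type of \boldmath $M_\K$}

From now on, $M = M_\K$ and $\vphi$ are given by \eqref{eq.M}. We denote by $u_h$ the canonical unitaries, both for $h \in \Lambda$ and for $h \in H$. Note that $Q \subset M^\vphi$. The restriction of $\wt\vphi = \vphi \ot \Tr$ to $\wt P = D \rtimes H$ is a multiple of the dual weight of the trace on $D$. Therefore,
\begin{equation}\label{eq.modular}
\sigma_t^{\wt\vphi}(u_f) = u_f \, e^{-itf} \quad\text{for all $f \in V$, $t \in \R$,}
\end{equation}
where $e^{-itf}$ is viewed as a unitary in $\cZ(D) = L^\infty(\R^2)$.

\begin{lemma}\label{lem.commutant}
We have $D' \cap \wt M = L^\infty(\R^2)$. The subalgebras $D \rtimes \K^2 \subset \wt M$ and $Q \subset M$ have trivial relative commutant. The factor $M$ is of type III$_1$ and every $d \in \K$ is an atom of $\class(\vphi)$.
\end{lemma}
\begin{proof}
Put $\cH = L^2(\wt Q) \ominus L^2(\wt R)$ and let $\varsigma \in \Lambda$ be the flip. The $D$-$\wt R$-bimodule $\cH$ is the direct sum of the amplifications $\cH_1$, $\cH_2$, $\cH_3$ of
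$$\ell^2(G \setminus B) \ot \ell^2(G) \; , \quad \ell^2(B) \ot (\ell^2(G) \ominus L^2(S)) \; , \quad (\ell^2(G) \ot \ell^2(G)) \, u_\varsigma \; .$$
The left-right action of $U \times B$ on $G \setminus B$ is free. So, the first leg of the first summand is a coarse $L(U)$-$L(B)$-bimodule. The second legs of the other two summands are multiples of the coarse $S$-$S$-bimodule and the coarse $S$-$L(B)$-bimodule. We thus find type I factors $F_j \subset B(\cH_j)$ that commute with the right action of $\wt R$, such that $F_1$ contains the left action of $L^\infty(\R^2)$, while $F_2$ and $F_3$ contain the left action of $S_\infty$.

Since $L^2(\wt P) = \bigoplus_{f \in V} u_f L^2(\wt R)$, the decomposition into reduced words gives an $\wt R$-bimodule $\cK$ such that
$$L^2(\wt M,\wt\vphi) \ominus L^2(\wt P) = \bigoplus_{f \in V} u_f \, (\cH \ot_{\wt R} \cK) \; .$$
Each summand is a $D$-$\wt R$-subbimodule. Fix $x \in D' \cap \wt M$ and $f \in V$. Let $e' = 1_Y \ot q$, where $Y \subset \R^2$ is a ball and $q \in S_\infty$ is a finite projection. Then $e = \alpha_f(e')$ is finite. Denote by $u_f\xi$ the $f$-component of the vector $xe$. We have $\xi = \xi e = e'\xi$, and $b\xi = \xi\alpha_f(b)$ for all $b \in e'De'$.

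It follows that the normal functional $X \mapsto \langle (X \ot 1)\xi,\xi \rangle$ on the commutant of the right $\wt R$-action on $\cH$ is supported under $e'$ and is $e'De'$-central. Its restriction to $F_1$ is given by a trace class operator commuting with $L^\infty(\R^2)$. Its restrictions to $F_2$ and $F_3$ are given by trace class operators supported under $q$ and commuting with $qS_\infty q$. Since these algebras are diffuse, all three restrictions are zero. So, $\xi = 0$.

We can let $e$ increase to $1$. Hence, for every finite projection $e_0 \in D$, the $f$-component of $xe_0 = \lim_e xee_0$ is zero. This holds for all $f$, so that $x \in \wt P$. The action $\alpha$ is free: elements of $H \setminus V$ act freely on $\cZ(D)$, and if $f \in V \setminus \{0\}$, then $\theta_{f(s)}$ is outer for a.e.\ $s$. Thus, $x \in \cZ(D)$.

Since $\K^2$ acts ergodically on $\R^2$, we get that $(D \rtimes \K^2)' \cap \wt M = \C 1$. A fortiori, $Q' \cap M = \C 1$. So, $M$ and $M^\vphi$ are factors, and Connes' invariant $S(M)$ is the spectrum of the modular operator of $\vphi$. Applying \eqref{eq.modular} to the constant functions $d \in \K \subset V$ and taking matrix entries of $u_d \in \wt M$, we see that every $d \in \K$ is an atom of $\class(\vphi)$. In particular, $M$ is of type III$_1$.
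\end{proof}

\section{Dual coactions and the modular group}

We write $\cC = \core(M)$, $L = L_\vphi(\R)$, $\cQ = Q \ovt L$, $\cR = R \ovt L$ and $\cP = \core(P)$. By \cite{Ued99}, we have $\cC = \cQ \ast_\cR \cP$. Both $\cR$ and $\cP$ are amenable, and $L$ is central in $\cQ$.

Fix a decomposition \eqref{eq.decomp} of $M$ and a homomorphism $\pi : \Gamma \to \cU(\cN)$ as in \eqref{eq.Deltapi}. Also fix a unital, normal, trace preserving and $\widehat\sigma$-equivariant embedding $\iota : \cQ \to \cC$. Except in Section \ref{sec.many}, this will be the inclusion map. We put
$$\rho = \Delta_\pi \circ \iota : \cQ \to \cC \ovt \cN \; .$$

\begin{lemma}\label{lem.gap}
Let $\cA$ be $\cR$ or $\cP$, and let $\cK$ be an $\cA$-$\cC$-bimodule. The unitary representation $\xi \mapsto \rho(u_h) \, \xi \, \rho(u_h)^*$ of $\Lambda$ on $(L^2(\cC) \ot_\cA \cK) \ot L^2(\cN)$ is weakly contained in the regular representation.
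\end{lemma}
\begin{proof}
Since $\cA$ is amenable, this $(\cC \ovt \cN)$-bimodule is weakly contained in $L^2(\cC) \ot L^2(\cN) \ot \cK$, where the left action is in the first two legs and the right action in the last two. The unitary $W$ of \eqref{eq.Deltapi}, acting in the first two legs, commutes with the right action. After conjugating by $W^*$, the representation of $\Lambda$ becomes the tensor product of $h \mapsto \iota(u_h)$ on $L^2(\cC)$ with another representation. The former extends normally to $L(\Lambda)$. So, the lemma follows from Fell's absorption principle.
\end{proof}

We call \emph{$\rho$-intertwiner} any row $v \in M_{1,n}(\cC \ovt \cN)$ with $\|v\|_2 < \infty$ for which there exists a normal $*$-homomorphism $\eta : \cQ \to M_n(\cQ \ovt \cN)$, not necessarily unital, such that $\rho(x)v = v\eta(x)$ for all $x \in \cQ$. We identify $a \in L$ with $a \ot 1$, and with the corresponding scalar matrices.

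\begin{lemma}\label{lem.intertwiners}
The $\rho$-intertwiners have the following properties.
\begin{enumerate}
\item If $v$ and $v'$ are $\rho$-intertwiners, the entries of $v^*v'$ belong to $\cQ \ovt \cN$.
\item There is a countable family of $\rho$-intertwiners $v_i$ that are partial isometries and satisfy $\sum_i v_iv_i^* = 1$.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ Let $\eta$ and $\eta'$ be the associated homomorphisms. Denote by $E$ the trace preserving expectation onto $\cQ \ovt \cN$, applied entrywise. Then $X = v^*v' - E(v^*v')$ satisfies $\eta(x)X = X\eta'(x)$ for all $x \in \cQ$. Therefore, $v \ot X \ot v'^*$ is a $\rho(\cQ)$-central vector in
$$\bigl(L^2(\cC) \ot_\cQ (L^2(\cC) \ominus L^2(\cQ)) \ot_\cQ L^2(\cC)\bigr) \ot L^2(\cN) \; .$$
The $\cQ$-bimodule $L^2(\cC) \ominus L^2(\cQ)$ is of the form $L^2(\cQ) \ot_\cR \cK$. By Lemma \ref{lem.gap} and the nonamenability of $\Lambda$, our vector is zero. This means that $E(v^*v)^{1/2} \, X \, E(v'^*v')^{1/2} = 0$. Denote by $s$ and $s'$ the supports of $E(v^*v)$ and $E(v'^*v')$. Since $v = vs$ and $v' = v's'$, we conclude that $X = sXs' = 0$.

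2.\ Fix a nonzero finite projection $p \in L$. Put $r = \rho(p)$ and $A = \rho(\cQ p)$. Let $(\vartheta_t)$ be the deformation of
$$\cM = \cC \ovt \cN = (\cQ \ovt \cN) \ast_{\cR \ovt \cN} (\cP \ovt \cN) \; .$$
We claim that $\vartheta_t \to \id$ uniformly on the unit ball of $A$.

Lemma \ref{lem.gap} applies to the bimodule $L^2(\widehat\cM) \ominus L^2(\cM)$. Since $G$ is nonamenable, there exist a finite set $F \subset G \times \{e\}$ and $C > 0$ such that $\|\xi\| \leq C \sum_{h \in F} \|[\rho(u_h),\xi]\|$ for all $\xi$ in this bimodule. Let $x$ be an element in the unit ball of $A$ that commutes with $\rho(u_h)$ for all $h \in F$. Put $\xi = \vartheta_t(x) - E_\cM(\vartheta_t(x))$ and $y_{h,t} = \vartheta_{-t}(\rho(u_h)) - \rho(u_h)$. Then,
$$\|[\rho(u_h),\xi]\|_2 \leq \|[y_{h,t},x]\|_2 \leq \|y_{h,t} \, r\|_2 + \|r \, y_{h,t}\|_2 \; .$$
The right hand side is independent of $x$ and tends to zero as $t \to 0$. By \eqref{eq.transv}, $\vartheta_t \to \id$ uniformly on these elements $x$. The same holds with the two copies of $G$ exchanged. Taking products, and using the single element $\rho(u_\varsigma p)$, we get uniform convergence on the group
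$$\cG = \{\rho(u_h a p) \mid h \in \Lambda \; , \; a \in \cU(L)\} \; ,$$
which generates $A$.

Assume that $\|\vartheta_t(u) - u\|_2 \leq \eps$ for all $u \in \cG$. Let $y$ be the element of minimal $2$-norm in the closed convex hull of $\{\vartheta_t(u)u^* \mid u \in \cG\}$. Then $\|y - r\|_2 \leq \eps$ and $\vartheta_t(b)y = yb$ for all $b \in A$. So, $\|\vartheta_t(b) - b\|_2 \leq 3\eps$ on the unit ball of $A$. This proves the claim.

Take a maximal family of nonzero partial isometries $v_i$ that are $\rho$-intertwiners with orthogonal ranges. The projection $q = 1 - \sum_i v_iv_i^*$ commutes with $\rho(\cQ)$. Assume that $q \neq 0$ and choose $p$ such that $qr \neq 0$. By Theorem \ref{thm.BHR}, $Aq \prec \cQ \ovt \cN$ or $Aq \prec \cP \ovt \cN$. Since $p$ is central in $\cQ$, the first possibility gives a new $\rho$-intertwiner and contradicts maximality. If $v$ witnesses the second, then $v \ot v^*$ is a nonzero $\rho(\cQ)$-central vector in $(L^2(\cC) \ot_\cP L^2(\cC)) \ot L^2(\cN)$, contradicting Lemma \ref{lem.gap}.
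\end{proof}

\begin{lemma}\label{lem.mu}
There is a unique map $\mu_\rho : L \to \cC \ovt \cN$ satisfying $\mu_\rho(a)v = va$ for all $a \in L$ and all $\rho$-intertwiners $v$. Whenever $(v_i)$ is a family of $\rho$-intertwiners with $\sum_i v_iv_i^* = 1$, we have
\begin{equation}\label{eq.mu}
\mu_\rho(a) = \sum_i v_i a v_i^* \; .
\end{equation}
The map $\mu_\rho$ is a normal unital $*$-homomorphism, its range commutes with $\rho(\cQ)$, and we have $(\widehat\sigma_s \ot \id) \circ \mu_\rho = \mu_\rho \circ \widehat\sigma_s$ for all $s \in \R$.
\end{lemma}
\begin{proof}
Define $\mu_\rho$ by \eqref{eq.mu}, using the family in point 2 of Lemma \ref{lem.intertwiners}. By point 1 of that lemma, $L$ commutes with $v_i^*v$ for every $\rho$-intertwiner $v$. So, $\mu_\rho(a)v = va$. This property implies uniqueness, multiplicativity and the validity of \eqref{eq.mu} for every family. Since $L$ is central in $\cQ$, each $v_iav_i^*$ commutes with $\rho(\cQ)$. Finally, $\widehat\sigma_s \ot \id$ preserves the set of $\rho$-intertwiners, so that equivariance follows from uniqueness.
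\end{proof}

We can now prove that the dual coaction is inner on $L$.

\begin{theorem}\label{thm.modular}
Let $\Delta : \cC \to \cC \ovt L(\Gamma)$ be the dual coaction of any decomposition of $M$. There exist partial isometries $v_i \in M_{1,n_i}(\cC \ovt L(\Gamma))$ with $\|v_i\|_2 < \infty$ and $\sum_i v_iv_i^* = 1$ such that
$$\Delta(a) = \sum_i v_i (a \ot 1) v_i^* \quad\text{for all $a \in L$.}$$
\end{theorem}
\begin{proof}
Apply Lemmas \ref{lem.intertwiners} and \ref{lem.mu} to $\rho = \Delta|_\cQ$. We get partial isometries $v_i$, with homomorphisms $\eta_i$, and the map $\mu = \mu_\rho$. We have to prove that $\mu = \Delta$ on $L$.

Define $\cE : \cC \ovt L(\Gamma) \to \cC$ such that $\Delta \circ \cE$ is the trace preserving expectation onto $\Delta(\cC)$. So, $\cE(aw_g \ot \ell_h) = \delta_{g,h} \, aw_g$ for all $a \in \core(N)$. Denoting by $\delta(\ell_g) = \ell_g \ot \ell_g$ the comultiplication of $L(\Gamma)$, we have
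\begin{equation}\label{eq.coass}
(\id \ot \delta) \circ \Delta = (\Delta \ot \id) \circ \Delta \quad\text{and}\quad (\cE \ot \id) \circ (\id \ot \delta) = \Delta \circ \cE \; .
\end{equation}
By Lemma \ref{lem.mu}, the element $\cE(\mu(\lambda_t))\lambda_t^*$ is $\widehat\sigma$-invariant and commutes with $Q$. It thus belongs to $Q' \cap M = \C 1$. We get a continuous function $\kappa : \R \to \C$ such that $\kappa(0) = 1$ and
$$\cE(\mu(\lambda_t)) = \kappa(t) \, \lambda_t \quad\text{for all $t \in \R$.}$$

Let $\rho_2$ be the restriction of $(\id \ot \delta) \circ \Delta$ to $\cQ$. It corresponds to $\pi(g) = \ell_g \ot \ell_g$, so that Lemma \ref{lem.mu} applies to $\rho_2$. By \eqref{eq.coass}, we have two families of $\rho_2$-intertwiners, namely
$$(\id \ot \delta)(v_i) \quad\text{and}\quad (\Delta \ot \id)(v_i) \; (1_{n_i} \ot v_j \ot 1) \; .$$
Their homomorphisms are $(\id \ot \delta) \circ \eta_i$ and $(\eta_j \ot \id) \circ \eta_i$, with all maps applied entrywise. In both families, the elements $vv^*$ sum up to $1$. Computing $\mu_{\rho_2}(\lambda_t)$ with each of them, we find that
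$$(\id \ot \delta)(\mu(\lambda_t)) = \sum_i (\Delta \ot \id)(v_i) \; (1_{n_i} \ot \mu(\lambda_t) \ot 1) \; (\Delta \ot \id)(v_i)^* \; .$$
We apply $\cE \ot \id$ to this equality. By \eqref{eq.coass}, the left hand side becomes $\kappa(t)\Delta(\lambda_t)$. The right hand side becomes $\sum_i v_i \, \kappa(t)\lambda_t \, v_i^* = \kappa(t)\mu(\lambda_t)$. Since $\kappa(t) \neq 0$ for $t$ close to $0$, the one-parameter groups $\Delta(\lambda_t)$ and $\mu(\lambda_t)$ coincide.
\end{proof}

\section{Proof of Theorem \ref{thm.main} and Corollary \ref{cor.main}}

We keep the decomposition of $M$ fixed. It amplifies to $\wt M$ and $\wt\cC$, and we still write $\Pi_F$, $\beta$ and $T$ for the amplified objects.

Put $\fn = \wt\cC \cap L^2(\wt\cC)$. We say that a subset of $\fn$ is \emph{concentrated} if it is bounded in operator norm and if $\|x - \Pi_F(x)\|_2 \to 0$ uniformly on this subset, as $F$ increases to $\Gamma$. Finite sets are concentrated. So is every norm bounded set that can be uniformly approximated in $\|\cdot\|_2$ by concentrated sets. The product of two concentrated sets is concentrated, because $\Pi_F(x)\Pi_{F'}(y)$ lies in the range of $\Pi_{FF'}$ and
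$$\|xy - \Pi_F(x)\Pi_{F'}(y)\|_2 \leq \|x - \Pi_F(x)\|_2 \, \|y\| + |F| \, \|x\| \, \|y - \Pi_{F'}(y)\|_2 \; .$$

We call a set of unitaries $\cF \subset \wt\cC$ \emph{tight} if it commutes with a sequence of finite projections $p_n$ increasing to $1$, such that every $\cF p_n$ is concentrated.

\begin{lemma}\label{lem.tight}
Tight sets have the following permanence properties.
\begin{enumerate}
\item If $\cF$ is tight, then $\cF y$ is concentrated for all $y \in \fn$, and $u\cF u^*$ is tight for all $u \in \cU(\wt\cC)$.
\item If $\cF_1$ and $\cF_2$ are tight, and if $\cF \subset \cF_1\cF_2$ commutes with a sequence of finite projections increasing to $1$, then $\cF$ is tight.
\item If a group of unitaries $\cG$ is tight, then $\cU(\cG'')$ is tight.
\end{enumerate}
\end{lemma}
\begin{proof}
1.\ The set $\cF y$ is uniformly approximated by the sets $(\cF p_n)y$. Also, $(u\cF u^*)(up_nu^*)$ equals $(up_n)(\cF p_n)(p_nu^*)$.

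2.\ Let $p_n$ be the projections for $\cF_2$. For every $y \in \fn$, the set $\cF y$ is uniformly approximated by subsets of the concentrated sets $(\cF_1p_n)(\cF_2p_n)y$.

3.\ Let $p$ be one of the projections for $\cG$ and let $\eps > 0$. Take $F$ such that $\|up - \Pi_F(up)\|_2^2 \leq \eps$ for all $u \in \cG$. Denote by $\widehat\Tr$ the canonical trace on the basic construction $\langle \wt\cC,\Pi_{\{e\}} \rangle$. We have $\widehat\Tr(p\Pi_Fp) = |F|\Tr(p)$. Let $a$ be the element of minimal $2$-norm in the closed convex hull of $\{u^*p\Pi_Fpu \mid u \in \cG\}$. Then $0 \leq a \leq 1$, $\widehat\Tr(a) < \infty$ and $a$ commutes with $\cG''$. Viewing $p$ as a vector, we have $\langle (1-a)p,p \rangle \leq \eps$. It follows that
$$\|up - a(up)\|_2^2 \leq \eps \quad\text{for all $u \in \cU(\cG'')$.}$$
For every positive $X$ in the basic construction and every $x \in \fn$, we have
$$\langle Xx,x \rangle = \widehat\Tr(X \, x\Pi_{\{e\}}x^*) \leq \|x\|^2 \, \widehat\Tr(X) \; .$$
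Hence, $\|(1 - \Pi_{F'})a(up)\|_2^2 \leq \widehat\Tr(a(1 - \Pi_{F'})a)$. This tends to zero as $F'$ increases to $\Gamma$, uniformly in $u$. Since $\eps$ was arbitrary, $\cU(\cG'')p$ is concentrated.
\end{proof}

\begin{proposition}\label{prop.Q}
There exists a nonzero positive element $a \in Q' \cap M_1$ such that $T(a)$ is bounded.
\end{proposition}
\begin{proof}
Let $p \in L$ be a nonzero finite projection. By Theorem \ref{thm.modular},
$$\Delta(\lambda_tp) = \sum_i v_i(\lambda_tp \ot 1)v_i^* \; .$$
The terms are orthogonal and their $2$-norms do not depend on $t$, so that the series converges in $\|\cdot\|_2$, uniformly in $t$. View $\cC \ovt L(\Gamma)$ as the crossed product for the trivial action. The sets $\{v_i(\lambda_tp \ot 1)v_i^* \mid t \in \R\}$ are then concentrated, by the product rule above. Since $\Delta$ is an isometry that preserves the degree in $\Gamma$, also $\{\lambda_tp \mid t \in \R\}$ is concentrated.

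Choose finite projections in $L$ and diagonal projections of finite rank in $B(\ell^2(\N)) \ovt B(\ell^2(\N))$, both increasing to $1$. Their tensor products commute with $L$, with $L^\infty(\R^2)$ and with $Q$. We use them in all applications of Lemma \ref{lem.tight}. By the previous paragraph, $\{\lambda_t \mid t \in \R\}$ is tight.

By \eqref{eq.modular}, we have $e^{-itf} = (u_f^*\lambda_tu_f)\lambda_{-t}$. So, $\{e^{itf} \mid t \in \R\}$ is tight for every $f \in V$. Taking for $f$ the two coordinate functions, we get that the group of all characters of $\R^2$ is tight. It generates $L^\infty(\R^2)$, so that $\cU(L^\infty(\R^2))$ is tight. By \eqref{eq.ident}, the set $\{u_h \mid h \in U \times \{e\}\}$ is tight.

Every element of $\mathrm{SL}_2(\Q)$ is a product of four elementary matrices, alternately upper and lower triangular. So, $G \times G$ is a product of eight conjugates of $U \times \{e\}$ inside $\Lambda$. Since $G \times G$ has index two, we conclude that $\{u_h \mid h \in \Lambda\}$ is tight. In particular, there is a finite set $F \subset \Gamma$ such that
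\begin{equation}\label{eq.lower}
\langle u_h^*\Pi_Fu_h \, p,p \rangle \geq \Tr(p)/2 \quad\text{for all $h \in \Lambda$.}
\end{equation}

Let $\mathcal{X} \subset M_1$ be the $\sigma$-weakly closed convex hull of $\{u_h^*\Pi_Fu_h \mid h \in \Lambda\}$. Every $X \in \mathcal{X}$ satisfies $0 \leq X \leq 1$ and $T(X) \leq |F| \, 1$, and is nonzero by \eqref{eq.lower}. On $\mathcal{X}$, the function $X \mapsto \vphi(T(X^2))$ is finite, strictly convex and lower semicontinuous. It is $\Lambda$-invariant because $Q \subset M^\vphi$. Its unique minimizer $a$ thus commutes with $Q$.
\end{proof}

It remains to show that the element $a$ automatically commutes with $P$.

\begin{proposition}\label{prop.M}
The element $a$ of Proposition \ref{prop.Q} commutes with $M$.
\end{proposition}
\begin{proof}
We view $a$ as an element of $\wt Q' \cap \wt M_1$. Define
$$\cB = (D \rtimes \K^2)' \cap \wt M_1 \; .$$
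Then $a \in \cB$ and $\cB$ is globally $\beta$-invariant. By Lemma \ref{lem.commutant}, $\cB^\beta = \C 1$. So, Lemma \ref{lem.integrable} applies. Denote by $I$ the set of minimal projections of $\cZ(\cB)$. Note that $T(z)$ is a finite scalar for every $z \in I$.

For each constant function $d \in \K \subset V$, the unitary $u_d$ normalizes $D \rtimes \K^2$. We thus get an action $\gamma_d = \Ad u_d$ of $\K$ on $\cB$ that commutes with $\beta$. We first prove that this action is trivial.

Take $f(s) = s_1$ and write $\tau_d$ for the translation by $(d,0)$. In $H$, we have the relation
\begin{equation}\label{eq.heis}
u_f \, u_{\tau_d} \, u_f^* = u_d \, u_{\tau_d} \quad\text{for all $d \in \K$.}
\end{equation}
Fix $z \in I$ and put $y = u_f^*zu_f$. Choose $z' \in I$ with $z'yz' \neq 0$. Let $E_D : \wt M \to D$ be the $\wt\vphi$-preserving expectation and define
$$\Phi : D' \cap \wt M_1 \to L^\infty(\R^2) : \Phi(X) = E_D(T(z'Xz')) \; .$$
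This map is bounded, normal and positive. Since $z'$ commutes with $u_{\tau_d}$, we have $\Phi \circ \Ad u_{\tau_d} = \alpha_{\tau_d} \circ \Phi$. Since $u_f$ normalizes $D$, we have $u_f^*\cB u_f \subset D' \cap \wt M_1$. The function $\Phi(y)$ is nonzero. We can thus choose a ball $Y \subset \R^2$ and $c > 0$ such that
$$\int_Y \alpha_{\tau_d}(\Phi(y)) \, ds \geq c \quad\text{for all $d \in \K \cap [-1,1]$.}$$
By normality, there is a finite set $I_0 \subset I$ whose sum $z_0$ satisfies
$$\int_Y \Phi(u_f^*(1 - z_0)u_f) \, ds < c \; .$$
By \eqref{eq.heis}, $u_{\tau_d} \, y \, u_{\tau_d}^* = u_f^*\gamma_d(z)u_f$. Comparing the two integrals, we see that $\gamma_d(z) \leq 1 - z_0$ is impossible when $|d| \leq 1$. So, $\gamma_d(z) \in I_0$ for these $d$.

By point 2 of Lemma \ref{lem.integrable}, the set $\{\gamma_d \mid d \in \K \cap [-1,1]\}$ is finite. The kernel of $\gamma$ thus contains arbitrarily small nonzero elements and is dense in $\R$. Hence, $\gamma(\K)$ equals this finite set. Since $\K$ is divisible, $\gamma$ is trivial.

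Let $H_1 < H$ be the normal subgroup generated by the translations and the constant functions. We have proven that $\cB = (D \rtimes H_1)' \cap \wt M_1$. Therefore, $\gamma_h = \Ad u_h$ defines an action of the entire group $H$ on $\cB$. It commutes with $\beta$ and so preserves the scalar valued weight $T|_\cB$.

Recall that $k = \operatorname{diag}(2,1/2) \in H_0$. Since $u_k \in \wt Q$, we have $\gamma_k(a) = a$. So, $z \mapsto T(az)$ is a nonzero, summable, $\gamma_k$-invariant function on $I$. It follows that $\gamma_k$ has a finite orbit in $I$. By point 2 of Lemma \ref{lem.integrable}, $\gamma_k^n = \id$ for some $n \geq 1$. Then $\gamma$ is trivial on $f' \circ k^n - f'$ for all $f' \in V$. Every linear function in $V$ is of this form. So, $V$ acts trivially on $\cB$. Since $\wt Q$ and the unitaries $(u_{f'})_{f' \in V}$ generate $\wt M$, the proposition is proven.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
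By Lemma \ref{lem.commutant}, $M$ is a factor of type III$_1$. Consider any decomposition \eqref{eq.decomp}. Propositions \ref{prop.Q} and \ref{prop.M} give a nonzero positive element $a \in M' \cap M_1 = J(N' \cap M)J$ such that $T(a)$ is bounded. So, $b = JaJ$ is a nonzero positive element of $N' \cap M$ and $\sum_g w_gbw_g^*$ is bounded. Then $E_N(b)$ is a nonzero positive element of $\cZ(N)$ and $\sum_g w_gE_N(b)w_g^*$ is bounded. Since $M$ is a factor, the action $(\Ad w_g)_{g \in \Gamma}$ on $\cZ(N)$ is ergodic. By point 1 of Lemma \ref{lem.integrable}, the decomposition is induced from a finite subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.main}]
Since $M$ has separable predual, only countable groups can occur. If $M = N \rtimes \Gamma$ and $N$ is a factor, then $\Gamma$ stabilizes the minimal central projection $1$. By Theorem \ref{thm.main}, $\Gamma$ is finite.

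For arbitrary $N$, let $z \in \cZ(N)$ be a minimal projection and $\Sigma$ its finite stabilizer. Then $zMz = Nz \rtimes \Sigma$. If $N$ were semifinite, $zMz$ would be semifinite as well, which is absurd.

Finally, let $N \subset M$ be an irreducible regular subfactor with expectation $E_N$. Let $\Gamma$ be the quotient of the normalizer of $N$ by $\cU(N)$, and choose representatives $w_g$ with $w_e = 1$. Since $w_g^*E_N(w_g) \in N' \cap M = \C 1$, we have $E_N(w_g) = 0$ for $g \neq e$. So, we get a decomposition \eqref{eq.decomp} in which $N$ is a factor. Hence, $[M:N] = |\Gamma| < \infty$.
\end{proof}

\section{Nonisomorphism results and proof of Proposition \ref{prop.many}}\label{sec.many}

\begin{proof}[Proof of Proposition \ref{prop.many}]
Let $\K$ and $\K'$ be countable subfields of $\R$ and let $\Psi : M_{\K'} \to M = M_\K$ be an isomorphism. Denote by $\psi$ the image under $\Psi$ of the state \eqref{eq.M} of $M_{\K'}$. The extension of $\Psi$ to the continuous cores restricts to a trace preserving, $\widehat\sigma$-equivariant embedding $\iota : \cQ \to \cC$ with $\iota(L) = L_\psi(\R)$.

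We apply Lemma \ref{lem.mu} to $\rho = \iota$, with the trivial group $\Gamma$ and $\cN = \C$. The unitary $\mu_\iota(\lambda_t)\iota(\lambda_t)^*$ is $\widehat\sigma$-invariant and commutes with $\Psi(Q)$. By Lemma \ref{lem.commutant}, it is a scalar. There thus exists an $s \in \R$ such that $\iota(\lambda_t)v = e^{ist} \, v\lambda_t$ for all $t \in \R$ and all $\iota$-intertwiners $v$. By Lemma \ref{lem.intertwiners}, it follows that $L_\psi(\R)p \prec L_\vphi(\R)$ for some nonzero finite projection $p \in L_\psi(\R)$.

The centralizer $M^\psi$ is a factor. By Proposition \ref{prop.VV}, every atom of $\class(\psi)$ is an atom of $\class(\vphi)$. By Lemma \ref{lem.commutant}, $\K'$ is therefore contained in the countable set of atoms of $\class(\vphi)$. So, for every $\K$, there are only countably many $r \in \R$ with $M_{\Q(r)} \cong M_\K$. The factors $(M_{\Q(r)})_{r \in \R}$ thus fall into a continuum of isomorphism classes.
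\end{proof}

\end{document}
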